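\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.7cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\Q{{\bf Q}}\def\Z{{\bf Z}}\def\C{{\bf C}}\def\R{{\bf R}}\def\A{{\bf A}}
\def\G{\mathbf{G}}\def\H{\mathbf{H}}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\Sp{\mathrm{Sp}}\def\GSp{\mathrm{GSp}}
\def\PGSp{\mathrm{PGSp}}\def\SO{\mathrm{SO}}\def\OO{\mathrm{O}}
\def\Hom{\mathrm{Hom}}\def\Spin{\mathrm{Spin}}\def\Std{\mathrm{Std}}
\def\diag{\mathrm{diag}}\def\ep{\varepsilon}

\title[Prescribed Hilbert modular threefolds]{Prescribed Hilbert modular threefolds and functorial lifts from $\mathbf{G}_2$ to $\mathbf{PGSp}_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

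\begin{document}

\begin{abstract}
Let $\pi$ be a tempered cuspidal representation of $\PGSp_6$ of Hodge type $(3,3)$, and let $F$ be any real \'etale quadratic algebra. We show that the Hilbert modular threefold of $\Q\times F$ contributes to the $\pi$-part of the cohomology of the Siegel sixfold exactly when the Spin $L$-function has a pole at $s=1$ and a local condition holds at the finitely many primes where $\pi$ is not generic. If there is a pole, the local conditions can always be met. This removes the non-vanishing hypothesis from the theorem of Cauchi, Lemma and Rodrigues Jacinto on the conjecture of Gross and Savin. When $\pi_f$ is generic, products of three modular curves already suffice. The main ingredient is a Hasse principle for Fourier coefficients of type $(4\,2)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article determines which of the Hilbert modular threefolds attached to the algebras $\Q\times F$ detect a pole of a Spin $L$-function of $\PGSp_6$. The answer turns out to be purely local.

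\subsection{Motivation}

Let $\pi=\pi_\infty\otimes\pi_f$ be a cuspidal automorphic representation of $\PGSp_6(\A)$, cohomological for the algebraic representation $V^\lambda$ of highest weight $\lambda=(\lambda_1,\lambda_2,\lambda_3)$. If its partial Spin $L$-function $L^S(s,\pi,\Spin)$ has a pole at $s=1$, then $\pi$ is a weak lift from a group of type $G_2$ \cite{GaS}, and Tate's conjecture calls for a cycle of codimension three on the Siegel sixfold. Gross and Savin \cite{GrS} predicted that a Hilbert modular threefold provides it.

Cauchi, Lemma and Rodrigues Jacinto \cite{CLR} fix a real \'etale quadratic algebra $F$ and consider
\[
\H=\H_F=\{g\in \mathrm{Res}_{(\Q\times F)/\Q}\GL_2 : \det g\in\mathbf{G}_m\}\subset \G=\GSp_6 .
\]
For $\lambda_1=\lambda_2+\lambda_3$ and $\lambda_3\le\mu\le\lambda_2$ they attach to $\H$ a cycle class $\mathcal{Z}^{[\lambda,\mu]}_{\H}$ with coefficients in $V^\lambda$. They prove that its pairing with a cuspidal harmonic $(3,3)$-form $\omega_\Psi$ is a non-zero multiple of
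\[
\mathrm{Res}_{s=1}\big(\mathcal{I}_S(\Phi,\Psi^{[\lambda,\mu]},s)\,L^S(s,\pi,\Spin)\big),
\]
where $\mathcal{I}_S$ is the ramified part of the integral of Pollack and Shah \cite{PS}. Their applications, including the one to the conjecture of Gross and Savin, assume that
\begin{equation}\label{hyp}
\mathcal{I}_S(\Phi,\Psi^{[\lambda,\mu]},1)\neq0 .
\end{equation}

There are two separate problems in \eqref{hyp}. One is archimedean: the vector is confined to the minimal $K$-type. The other is global: $\mathcal{I}_S$ vanishes identically unless $\pi$ has a Fourier coefficient of type $(4\,2)$ attached to the given $F$. In \cite[\S7]{CLR} this is compared with the coefficient of a form on $G_2$ attached to $\Q\times F$. A theorem of Gan \cite{Gan} provides a non-zero coefficient on $G_2$ for some \'etale cubic algebra, but it gives no control on the algebra, which might be a field. We solve both problems.

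\subsection{Main results}

We make the following assumptions.
\begin{itemize}
\item[\textbf{(DS)}] $\pi_\infty$ is the discrete series of Hodge type $(3,3)$ in the $L$-packet of $V^\lambda$.
\item[\textbf{(T)}] $\pi_p$ is tempered for every prime $p$.
\end{itemize}
The second follows from the Steinberg hypothesis of \cite{CLR}, by \cite[Lemma 2.7]{KS}. Write $F=\Q[t]/(t^2-D)$ with $D>0$, let $\chi_F$ be its quadratic character, and let $(U_P,\psi_D)$ be the datum defining the coefficient of type $(4\,2)$ (see \S\ref{ss:notation}). We call $F$ \emph{admissible} for $\pi$ if
\begin{equation}\label{adm}
\Hom_{U_P(\Q_p)}(\pi_p,\psi_D)\ne0
\end{equation}
for every prime $p$. The condition at $p$ depends only on $\pi_p$ and $F\otimes\Q_p$.

\begin{theorem}[Theorem \ref{thm:main}]\label{intro1}
Assume \textbf{(DS)} and \textbf{(T)}. For every real \'etale quadratic algebra $F$, the following are equivalent.
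\begin{enumerate}
\item $\lambda_1=\lambda_2+\lambda_3$, and $\langle\mathcal{Z}^{[\lambda,\mu]}_{\H_F,B},[\omega_\Psi]\rangle\neq0$ for some $\mu$ and some $\Psi_f\in\pi_f$.
\item The period of $\pi$ over $\H_F$ is not identically zero.
\item $L^S(s,\pi,\Spin)$ has a pole at $s=1$ and $F$ is admissible for $\pi$.
\end{enumerate}
These conditions imply \eqref{hyp} for suitable $\mu$, $\Psi_f$ and $\Phi$.
\end{theorem}

\begin{theorem}[Theorem \ref{thm:exist}]\label{intro2}
Assume \textbf{(DS)} and \textbf{(T)}. Condition \eqref{adm} holds for every $F$ when $\pi_p$ is generic, and in particular when it is unramified. If $L^S(s,\pi,\Spin)$ has a pole at $s=1$, then a positive proportion of the real quadratic fields are admissible.
\end{theorem}

For the conjecture of Gross and Savin this gives the following sharp form of \cite[Theorem 8.6]{CLR}.

\begin{corollary}[Corollary \ref{cor:GS}]\label{intro3}
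Let $\pi$ be a cohomological cuspidal representation of $\PGSp_6(\A)$ with a Steinberg component, which is a theta lift of a cuspidal representation $\sigma$ of the split or the compact form of $G_2$. The trivial summand of the Galois representation $M_\ell(\pi_f)=M_\ell(\sigma_f)\oplus\mathbf{1}$ is generated by one of the classes $\mathcal{Z}^{[\lambda,\mu]}_{\H_F}$, at some level, if and only if $F$ is admissible. Admissible $F$ always exist.
\end{corollary}

Thus cubic fields are never needed. If all the $\pi_p$ are generic, for instance if each is unramified or Steinberg, then every $F$ works. This includes $F=\Q\times\Q$, for which the cycle parametrizes products of three elliptic curves.

These results rest on a Hasse principle which does not require a pole.

\begin{theorem}[Theorem \ref{thm:hasse}]\label{intro4}
Assume \textbf{(DS)} and \textbf{(T)}. Let $F$ be real and, if it is a field, suppose that $\pi\not\simeq\pi\otimes\chi_F$. Then $\pi$ has a non-zero Fourier coefficient of type $(4\,2)$ attached to $F$ if and only if $F$ is admissible.
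\end{theorem}

\begin{remark}
When $\lambda_2=\lambda_3$, for instance for constant coefficients, there is only one $\mu$. Otherwise we do not determine which $\mu$ occur. We do not treat a prescribed cubic field, nor non-tempered $\pi$. Like \cite{KS}, and hence \cite{CLR}, we use Arthur's classification \cite{Art}.
\end{remark}

\subsection{Overview of the proofs}

To prove Theorem \ref{intro4} we lift $\pi$ to the quasi-split orthogonal group in eight variables with discriminant algebra $F$. The algebra is then part of the group, and the lift $\Pi$ is non-zero by the Rallis inner product formula. Its Bessel coefficients are automorphic functions on forms of $\SO_5$, and it suffices to find one which lives on the split form and is globally generic. On $\SO_5$ this last property can be tested locally. We force it at the bad primes by the choice of a vector, while at the real place and at the good split primes the local Gross--Prasad theorem makes it automatic. The difficulty is to avoid ramification at all the other inert primes simultaneously. For this we show that suitable Bessel coefficients control the Fourier coefficients of a cusp form on $\SL_2$, and we find a non-zero one indexed by a split prime.

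The archimedean problem is solved without computing the integral. Using the Fock model for $(\Sp_6,\OO(4,2))$, we prove that no non-zero $\SL_2(\R)^3$-invariant functional vanishes on the minimal $K$-type.

Several steps adapt known ideas. The transfer of coefficients under the theta correspondence follows \cite{Fur,GZ}. Prescribing local components of a period is in the spirit of \cite{PSP}. The passage to a primitive coefficient, and from there to a form in one variable, is modelled on work of Zagier \cite{Zag} and Saha \cite{Sah} on Siegel forms of degree two. Subregular coefficients were studied for unitary groups in at most four variables by Jiang and Zhang \cite{JZ}.

\subsection{Structure of the manuscript}

Section \ref{s:prelim} collects notation and known results. Section \ref{s:arch} treats the real place. In Section \ref{s:theta} we move the problem to the orthogonal group, and in Section \ref{s:bessel} we prove the Hasse principle. Section \ref{s:cycles} contains the applications to cycles.

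\section{Preliminaries}\label{s:prelim}

\subsection{Fourier coefficients}\label{ss:notation}

Let $\psi$ be the standard character of $\Q\backslash\A$, and put $[R]=R(\Q)\backslash R(\A)$. Automorphic forms are smooth but need not be $K$-finite. Let $R$ be unipotent. A space of automorphic forms \emph{supports} $(R,\chi)$ if the coefficient $\int_{[R]}\varphi(rg)\chi^{-1}(r)dr$ is not identically zero on it. A smooth representation of a $p$-adic group supports $(R,\chi)$ if its $(R,\chi)$-coinvariants are non-zero. In both settings this property passes to subgroups and to rational conjugates. Moreover, if a supported character of $R'\supset[R,R]$ is trivial on $[R,R]$, then one of its extensions to $R$ is supported. We call this \emph{expanding to $R$}.

Let $e_1,e_2,e_3,f_1,f_2,f_3$ be the symplectic basis of $\Q^6$ and let $\nu$ be the similitude character. We write $\pm\ep_i\pm\ep_j$, $\pm2\ep_i$ for the roots and $x_\alpha$ for the root groups. Let $U_3=\{n(u):u={}^tu\}$ and $U_K$ be the unipotent radicals of the Siegel and Klingen parabolics. Let $U_0\subset\GL_3$ consist of the maps $n_0(v):e_j\mapsto e_j+v_je_1$ ($j=2,3$), and put $U_P=U_0U_3$. For a binary quadratic form $T=(T_{ij})_{i,j=2,3}$ and a vector $z=(z_2,z_3)$, set
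\[
\psi_{T,z}\big(n_0(v)n(u)\big)=\psi\Big(z_2v_2+z_3v_3+\sum_{i,j\ge2}T_{ij}u_{ij}\Big).
\]
Then $\psi_D=\psi_{T_D,(1,0)}$, where $T_D=\diag(-D,1)$. The pairs $(T,z)$ with $T(z)\neq0$ and with $-\det T$ in the square class of $D$ form one orbit under the Levi subgroup $\GL_2\times\GL_1^2$ of $\G$.

\subsection{Discrete series and their theta lifts}\label{ss:ds}

From now on $\pi$ satisfies \textbf{(DS)} and \textbf{(T)}, unless stated otherwise. Put $(a_1,a_2,a_3)=(\lambda_1+3,\lambda_2+2,\lambda_3+1)$. The restriction of $\pi_\infty$ to $\Sp_6(\R)$ is $\pi_{\infty,1}\oplus\overline{\pi}_{\infty,1}$. Here $\pi_{\infty,1}$ has Harish-Chandra parameter $(a_2,a_3,-a_1)$, and its minimal $\mathrm{U}(3)$-type $\tau_{\min}$ has highest weight $(\lambda_2+2,\lambda_3+2,-\lambda_1-4)$ \cite[\S2.5]{CLR}. It is not generic.

By \cite[Theorem 15, Corollary 23]{Pau}, the only real orthogonal group in six variables to which $\pi_{\infty,1}$ lifts is $\OO(4,2)$, and the lift is the discrete series of parameter $(a_2,a_3;a_1)$. Its lift to $\OO(4,4)$ is a discrete series of parameter $(a_2,a_3;a_1,0)$. For $\overline{\pi}_{\infty,1}$ the two sides of the signature are exchanged.

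Write $\delta_a=\mathrm{Ind}_{W_\C}^{W_\R}(z/\bar z)^a$. The $L$-parameter of $\pi_{\infty,1}$ is $\delta_{a_1}\oplus\delta_{a_2}\oplus\delta_{a_3}\oplus\mathrm{sgn}$.

\begin{lemma}\label{lem:L}
If $F$ is real, the degree seven function $L^S(s,\pi,\Std\otimes\chi_F)$ is holomorphic and non-zero at $s=1$.
\end{lemma}

\begin{proof}
By \textbf{(T)}, the Arthur parameter of a cuspidal constituent of $\pi|_{\Sp_6}$ is a sum of unitary cuspidal representations of general linear groups \cite{Art}. None of them is $\chi_F$, since the archimedean parameter does not contain the trivial character. Now apply \cite{JS}.
\end{proof}

\subsection{Cusp forms on $\SO_5$}

In the split group $\SO_5\simeq\PGSp_4$, the unipotent radical $N'$ of the stabilizer of an isotropic line is a ternary quadratic space. We call the character of $N'$ attached to a vector $y$ \emph{split} if $y^\perp$ is a hyperbolic plane. Over $\Q_p$ this is an open condition.

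\begin{proposition}\label{prop:SO5}
Let $\tau$ be a cuspidal automorphic representation of the split $\SO_5$ which is generic at some prime. If $\tau_v$ is not generic, then it is tempered, and:
\begin{enumerate}
\item for finite $v$, it is ramified and supports no split character of $N'$;
\item for $v=\infty$, its parameter is $\delta_{c_1}\oplus\delta_{c_2}$ with $c_j\in\frac12+\Z_{\ge0}$, and its character of the component group is $-1$ on each summand.
\end{enumerate}
If every $\tau_v$ is generic, then $\tau$ has a non-zero Whittaker coefficient.
\end{proposition}

\begin{proof}
The local packets of non-generic Arthur parameters contain no generic representation \cite{Sch2}. Hence $\tau$ has a generic parameter, and each $\tau_v$ lies in an $L$-packet with a generic member \cite{Art,Sch1}. At a prime, a non-generic member of such a packet is a tempered ramified representation lifted from the anisotropic quaternary quadratic space \cite{GT}. That space contains no hyperbolic plane, which gives (1). At infinity, the non-generic members are the holomorphic discrete series and their limits, which gives (2). Finally, descent \cite{GRS} produces a globally generic cuspidal representation with the parameter of $\tau$. If all $\tau_v$ are generic, it equals $\tau$ by multiplicity one \cite{Art}.
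\end{proof}

\section{The archimedean period}\label{s:arch}

Let $\mathfrak{h}_0=\mathfrak{sl}_2^3\subset\mathfrak{sp}_6$. As in \cite[\S4.2]{CLR}, the group $\SO(2)^3$ is the diagonal torus of $\mathrm{U}(3)$.

\begin{theorem}\label{thm:arch}
Let $\Lambda$ be a non-zero $\mathfrak{h}_0$-invariant linear form on the Harish-Chandra module of $\pi_{\infty,1}$. Then $\lambda_1=\lambda_2+\lambda_3$, and $\Lambda$ does not vanish on $\tau_{\min}$.
\end{theorem}

\begin{proof}
\textit{Step 1.} The Fock model of $(\SL_2,\OO(4,2))$ is $\mathcal{F}=\C[x,u,w]$, where $x$ is a vector variable in $\C^4$, with quadratic form $q$ and Laplacian $\Delta$. Up to non-zero constants in each term, $\mathfrak{sl}_2$ acts by
\[
q(x)+\partial_u\partial_w,\qquad \Delta+uw,\qquad \deg_x-\deg_u-\deg_w+1 .
\]
The subgroup $\SO(2)\subset\OO(4,2)$ has weight $\deg_u-\deg_w$. The weight one part $\mathfrak{q}^+$ of $\mathfrak{so}(4,2)_\C$ acts on $\C[x,u]$ through multiplication by the coordinates of $ux$.

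These formulas show that the coinvariants $L=\mathcal{F}/\mathfrak{sl}_2\mathcal{F}$ are spanned by the $h(x)u^{n+1}$ and the $h(x)w^{n+1}$, with $h$ of degree $n$ modulo $q$. The $\SO(2)$-weight $0$ is absent, so these two families span $\mathfrak{so}(4,2)$-submodules, and $L=L^+\oplus L^-$. Omitting the powers of $u$, we see that $(L^+)^{\otimes r}$ is a quotient of
\begin{equation}\label{eq:Lr}
\C[x_1,\dots,x_r]/(q(x_1),\dots,q(x_r)).
\end{equation}
Here $\mathfrak{q}^+$ multiplies by the coordinates of $x_1+\dots+x_r$, and the $\SO(2)$-weight is the degree plus $r$.

\textit{Step 2.} By \S\ref{ss:ds} there is a surjection $\mathcal{F}^{\otimes3}\to\pi_{\infty,1}\otimes\rho$. Here $\rho$ is the holomorphic discrete series of $\SO(4,2)^\circ$ whose lowest $\SO(4)\times\SO(2)$-type is $(\lambda_2+1,\lambda_3+1;\lambda_1+5)$. Composing with $\Lambda$ gives a surjection $L^{\otimes3}\to\rho$.

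For a weight $(m_1,m_2;k)$ put $t=k-m_1$. The weights of $\mathfrak{q}^+$ have $t\ge0$, so all weights of $\rho$ have $t\geq4$. All weights of $L^-$ have $t<0$. For $r\le2$, the module $(L^+)^{\otimes r}$ is generated by vectors with $t=r$. Indeed, for $r=1,2$ one can take in \eqref{eq:Lr} the harmonic highest weight vectors in $x_1$ alone. It follows that $(L^+)^{\otimes r}\otimes(L^-)^{\otimes(3-r)}$ is generated by vectors with $t\le2$, and so maps to zero in $\rho$. Therefore $(L^+)^{\otimes3}\to\rho$ is onto.

\textit{Step 3.} Choose a polynomial $P$ in the span of the products $\prod_{j}h_j(x_j)u_j^{\deg h_j+1}$ which is a highest weight vector of type $(\lambda_2+1,\lambda_3+1;\lambda_1+5)$ and has non-zero image in $\rho$. It has degree $\lambda_1+5$ in the $u_j$ and degree $\lambda_1+2$ in the $x_j$. It survives in the $\mathfrak{q}^+$-coinvariants of $(L^+)^{\otimes3}$, which are a quotient of
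\[
\C[x_1,x_2]/(q(x_1),q(x_2),q(x_1+x_2)).
\]
This is the space of pluriharmonic polynomials in two vectors, where the $\SO(4)$-type $(m_1,m_2)$ occurs only in degree $m_1+|m_2|$ \cite{KV}. Hence $\lambda_1=\lambda_2+\lambda_3$.

The degree of $P$ in the $x_j$ is now the sum of the entries of its $\SO(4)$-weight. So $P$ involves only the two isotropic coordinates of positive weight. By $(\GL_2,\GL_3)$-duality, the $\mathrm{U}(3)$-types generated by $P$ occur in the tensor product of those with highest weights $(1,1,1)$, $(\lambda_2+1,\lambda_3+1,0)$ and $(0,0,-\lambda_1-5)$. The Cartan component of this product is $\tau_{\min}$. The other highest weights are smaller by sums of positive compact roots, so they do not occur in $\pi_{\infty,1}$. The image of $P$ thus lies in $\tau_{\min}\otimes\rho$, and $\Lambda$ does not kill it.
\end{proof}

Let $\mathcal{P}_\H(\Psi)=\int_{Z_\G(\A)\H(\Q)\backslash\H(\A)}\Psi(h)\,dh$. Recall from \cite[\S4]{CLR} that $\Psi^{[\lambda,\mu]}=\Psi_\infty^{[\lambda,\mu]}\otimes\Psi_f$, with $\Psi_\infty^{[\lambda,\mu]}$ of weight zero in $\tau_{\min}$.

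\begin{corollary}\label{cor:arch}
If $\mathcal{P}_\H\neq0$ on $\pi$, then $\lambda_1=\lambda_2+\lambda_3$ and $\mathcal{P}_\H(\Psi^{[\lambda,\mu]})\ne0$ for some $\mu$ and $\Psi_f$.
\end{corollary}

\begin{proof}
An element of $\H(\R)$ of negative similitude exchanges $\pi_{\infty,1}$ and $\overline\pi_{\infty,1}$. By continuity, Theorem \ref{thm:arch} therefore applies to $\Lambda=\mathcal{P}_\H(\,\cdot\otimes\Psi_f)$ for some $\Psi_f$. Being invariant under the torus, $\Lambda$ is non-zero on the weight zero subspace of $\tau_{\min}$, whose dimension is $\lambda_2-\lambda_3+1$. The vectors $\Psi_\infty^{[\lambda,\mu]}$ are linearly independent by \cite[Theorem 4.2, Proposition 4.6]{CLR}, so they form a basis of it.
\end{proof}

\section{Fourier coefficients and the theta lift to $\OO_8$}\label{s:theta}

\subsection{Two lemmas on coefficients of type $(4\,2)$}

In this subsection $D$ may have either sign.

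\begin{lemma}\label{lem:z}
If $\pi$ supports $(U_P,\psi_{T,z})$ for some $z$ and some $T$ with $-\det T\in D\,\Q^{\times2}$, then it supports $(U_P,\psi_D)$.
\end{lemma}

\begin{proof}
Cuspidality along $U_K$ gives $z\neq0$, and we are done if $T(z)\ne0$. Otherwise we may assume $z=(1,0)$, $T_{22}=T_{33}=0$ and $T_{23}\ne0$. Let $R$ be the unipotent radical of the stabilizer of $\langle e_1,e_3\rangle$. Restrict to $R\cap U_P$, expand to $R$, and conjugate by a suitable element of $x_{2\ep_2}(\Q)$. We obtain a supported character $\chi$ of $R$ which is non-trivial exactly on the root groups of $\ep_1-\ep_2$ and $\ep_2+\ep_3$.

This character is fixed by a diagonal $\SL_2$ in the Levi subgroup $\GL_2\times\SL_2$, with unipotent subgroup $Y=\{x_{2\ep_2}(t)x_{\ep_1-\ep_3}(\kappa t)\}$ for some $\kappa\ne0$. On $[\SL_2]$ the $\chi$-coefficient of a cusp form tends to zero at infinity, so it cannot be a non-zero constant. Since $Y(\A)$ and $\SL_2(\Q)$ generate $\SL_2(\A)$, it follows that $\pi$ supports an extension of $\chi$ to $RY$ which is non-trivial on $Y$.

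Restrict it to $RY\cap U_P$ and expand to $U_P$. This gives a supported character $\psi_{T',z'}$, non-trivial on $Y$, with $T'_{33}=0$, $T'_{23}\ne0$ and $z_2'\ne0$. Conjugation by $x_{\ep_3-\ep_2}(\Q)\subset R(\Q)$ does not change its restriction to $RY\cap U_P$, and allows us to take $z'_3=0$. Then $T'_{22}\ne0$, so $T'(z')\neq0$.
\end{proof}

\begin{lemma}\label{lem:gen}
Let $\varsigma$ be a smooth representation of $\Sp_6(\Q_p)$ with a Whittaker functional whose character on $U_3$ is $\psi(u_{33})$. Then $\varsigma$ supports $(U_P,\psi_{T_D,(0,1)})$ for every $D\in\Q_p^\times$.
\end{lemma}

\begin{proof}
Let $\mathcal{M}$ be the space of coinvariants, for the character $\psi_{T_D,(0,1)}$, under all root groups of $U_P$ except $x_{2\ep_2}$. It does not depend on $D$. If we also omit $x_{\ep_2+\ep_3}$, we get a representation of the Jacobi group formed by $\SL(\langle e_2,f_2\rangle)$ and the roots $\ep_3\pm\ep_2$, $2\ep_3$, with central character $\psi$. By the Stone--von Neumann theorem, $\mathcal{M}$ is therefore a genuine representation of $\widetilde{\SL}_2(\Q_p)$. The group $x_{2\ep_2}$ acts naturally, and so does the torus up to a twist. We must show that $\mathcal{M}$ supports every non-trivial character of $x_{2\ep_2}$.

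Consider the Jacquet module of $\mathcal{M}$. Apply Stone--von Neumann to the Heisenberg group with roots $\ep_1-\ep_2$, $\ep_2-\ep_3$, $\ep_1-\ep_3$. It allows us to replace coinvariants under $x_{\ep_1-\ep_2}$ by coinvariants under $x_{\ep_2-\ep_3}$, at the cost of another twist of the torus action. The resulting space supports a non-trivial character of $x_{\ep_2-\ep_1}$, by genericity for the ordering $e_2,e_1,e_3$. It thus contains the regular representation $C_c^\infty(\Q_p^\times)$ of the torus \cite{BZ}.

Hence some cyclic submodule of $\mathcal{M}$ has a Jacquet module which is finitely generated and infinite-dimensional, and so has infinitely many characters as quotients. By Frobenius reciprocity this submodule maps onto an irreducible principal series, which supports every character of $x_{2\ep_2}$. We conclude by exactness of coinvariants.
\end{proof}

An unramified tempered $\pi_p$ is an irreducible principal series \cite{Key}. By the Casselman--Shalika formula, Lemma \ref{lem:gen} applies to the $\Sp_6(\Q_p)$-module generated by its spherical vector.

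\subsection{The lift}

Until the end of Section \ref{s:bessel}, we assume that $F$ is real and admissible, and that $\pi\not\simeq\pi\otimes\chi_F$ if $F$ is a field.

\begin{lemma}\label{lem:pi0}
The restrictions to $\Sp_6(\A)$ of the forms in $\pi$ contain an irreducible representation $\pi^0$ such that each $\pi_p^0$ supports $(U_P,\psi_{T_D,z})$ for some $z\ne0$.
\end{lemma}

\begin{proof}
Choose an irreducible $\Sp_6(\A)$-submodule $\mathcal{V}\subset\pi$ whose finite components have this property. This is possible by admissibility and the preceding remark. The property is preserved under conjugation by elements whose similitude is a local norm from $F$, because such norms are similitude factors of $T_D$.

If every $\Psi\in\mathcal{V}$ vanished on the kernel of $\chi_F\circ\nu$, we would have $\chi_F\neq1$ and $\Psi\cdot(\chi_F\circ\nu)=-\Psi$, contrary to our assumption. So some $\Psi\in\mathcal{V}$ is non-zero at a point $g$ of this kernel. Multiplying $g$ by an element of $\G(\Q)$, we may suppose that $\nu(g)$ is a norm everywhere. Take for $\pi^0$ the restriction of $g\mathcal{V}$.
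\end{proof}

Let $V_F=(\Q^2,T_D)$, which is the norm form of $F$. Let $V=X\oplus V_F\oplus X^*$, where $X$ and $X^*$ are isotropic with dual bases $b_i$, $b_i^*$ for $1\le i\le3$. Write $q$ for the quadratic form of $V$ and $(\ ,\ )$ for its bilinear form. For $b$ isotropic and $v\perp b$, put $E(b,v)=\exp(b\wedge v)\in\SO(V)$.

Let $U_X$ be the unipotent radical of the stabilizer of $X$. Its characters are given by $\psi_\xi(E(b,v))=\psi((\xi b,v))$, with $\xi\in\Hom(X,V_F)$. The surjective $\xi$ form a single $\GL(X)$-orbit. It contains the map $\xi_0$ which kills $b_1$ and sends $b_2,b_3$ to the standard basis of $V_F$.

\begin{proposition}\label{prop:theta}
The theta lift of $\pi^0$ to $\OO(V)$ is cuspidal and non-zero. Let $\Pi$ be an irreducible summand of it.
\begin{enumerate}
\item Every $\Pi_p$ supports $(U_X,\psi_{\xi_0})$.
\item If $\Pi$ supports $(U_X,\psi_{\xi_0})$, then $\pi$ supports $(U_P,\psi_D)$.
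\end{enumerate}
\end{proposition}

\begin{proof}
View $U_0$ inside $\GL(X)$. Extend $\psi_{\xi_0}$ to a character $\chi_z$ of $U_0U_X$ by $n_0(v)\mapsto\psi(z_2v_2+z_3v_3)$, with $z\ne0$. Realize the Weil representation $\omega$ on Schwartz functions of $w\in\Hom(X,\Q^6)$ with values in the Weil representation $\omega_F$ attached to $V_F$. On the value at $w$, the group $[U_X,U_X]=\wedge^2X$ acts through the pull-back of the symplectic form. For $v\in V_F$, the element $E(b,v)$ acts through the element $w(b)\otimes v$ of the Heisenberg group. Finally $u\in U_0$ acts by $w\mapsto wu$.

So only those $w$ with isotropic image and with $\ker w\subset\langle b_1\rangle$ contribute to $\chi_z$. Those with $w(b_1)=0$ are fixed by $U_0$, and drop out since $z\ne0$. The others form the $\Sp_6$-orbit of $w_0:b_i\mapsto e_i$, whose stabilizer is $U_3$. At $w_0$, the $\psi_{\xi_0}$-equivariant functional on $\omega_F$ is evaluation at $\xi_0$ in the Schr\"odinger model. On it $U_3$ acts through the Gram matrix $\diag(0,T_D)$. Since $w_0u=uw_0$ for $u\in U_0$, we obtain at each prime
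\[
\omega_{U_0U_X,\chi_z}\simeq\mathrm{ind}_{U_P}^{\Sp_6}\,\psi_{T_D,-z}
\]
(compare \cite{GZ}). Globally, the same orbit analysis expresses the $\chi_z$-coefficient of the theta kernel as the sum over $U_P(\Q)\backslash\Sp_6(\Q)$ of a left $(U_P(\A),\psi_{T_D,-z})$-equivariant function.

By Lemma \ref{lem:pi0}, Frobenius reciprocity and unitarity of $\pi^0_p$, the big theta lift of $\pi_p^0$ supports some $\chi_z$. This lift is irreducible because $\pi_p^0$ is tempered (\cite[Appendix C]{GI}, \cite[Lemma 5.2]{Ato}). By \S\ref{ss:ds}, $\pi^0_\infty$ lifts to $\OO(4,4)$ but not to $\OO(3,3)$. Hence the earlier global lifts in the Witt tower vanish, and the lift to $\OO(V)$ is cuspidal.

For the pair $(\Sp_{2n},\OO_{2n+2})$, such a lift is non-zero as soon as all local lifts are non-zero and the standard $L$-function, twisted by the discriminant character, is holomorphic and non-zero at $1$ \cite[Theorem 1.4(ii)]{GQT}. The latter holds by Lemma \ref{lem:L}, as tempered local factors are regular at $1$. This proves the first assertion and (1).

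For (2), expand to $U_0U_X$. The extension with $z=0$ is trivial on the unipotent radical of the stabilizer of $\langle b_1\rangle$, so cuspidality forces $z\ne0$. Unfolding the global formula above shows that $\pi$ supports $\psi_{T_D,-z}$. Now use Lemma \ref{lem:z}.
\end{proof}

\section{Bessel coefficients and the Hasse principle}\label{s:bessel}

\subsection{Bessel coefficients}

Put $V_2=\langle b_1,b_1^*\rangle$, $V_4=V_2\oplus V_F$ and $V_6=V_4\oplus\langle b_2,b_2^*\rangle$. The stabilizer of $\langle b_3\rangle$ is $MN$, with $M=\GL_1\times\OO(V_6)$ and $N=E(b_3,V_6)$. For $x\in V_6$ let $\psi_x(E(b_3,v))=\psi((x,v))$. Write $\varphi_x$ for the $(N,\psi_x)$-coefficient of $\varphi\in\Pi$, and $\mathcal{B}_{p,x}$ for the $(N,\psi_x)$-coinvariants of $\Pi_p$.

If $q(x)\neq0$, let $G_x=\OO(x^\perp)\subset\OO(V_6)$ and $G_x^0=\SO(x^\perp)$. The group $G_x^0$ is the split $\SO_5$ exactly when $q(x)$ is a norm from $F$. By Witt's theorem, $x$ can then be moved into $V_F$.

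\begin{lemma}\label{lem:exchange}\leavevmode
\begin{enumerate}
\item If $q(x)$ is a non-zero norm from $F\otimes\Q_p$, then $\mathcal{B}_{p,x}$ supports a split character.
\item Let $q(x)$ be a non-zero norm from $F$. If the restriction of some $\varphi_x$ to $G_x^0(\A)$ has a non-zero Whittaker coefficient, then $\Pi$ supports $(U_X,\psi_{\xi_0})$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $x,y$ is an orthogonal basis of $V_F$.

(1) By Proposition \ref{prop:theta}, $\Pi_p$ supports $\psi_\xi$ for $\xi(b_1,b_2,b_3)=(y,0,x)$. Let $A=E(b_1,\langle b_2,y\rangle)$. Restrict to $(N\cap U_X)A$ and expand to $NA$. On $N$ we obtain $\psi_{x'}$ with $x'\in x+\langle b_1,b_2\rangle$. The group $E(\langle b_1,b_2\rangle,x)$ centralizes $A$ and permutes these $x'$ transitively, so we may take $x'=x$. Now expand from $A$ to $N'=E(b_1,\langle b_2,y,b_2^*\rangle)$. The resulting character is attached to a vector $y+tb_2$, so it is split.

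(2) Use the Borel subgroup of $G_x^0$ fixing $\langle b_1\rangle\subset\langle b_1,b_2\rangle$. Restrict the composite character to $(N\cap U_X)(G_x^0\cap U_X)$ and expand to $U_X$. We obtain $\psi_\xi$ with $\xi(b_3)=x$ and $(\xi(b_2),y)\ne0$. Such a $\xi$ is surjective.
\end{proof}

\subsection{The split places}

Let $K_p\subset\OO(V)(\Q_p)$ be the stabilizer of the lattice spanned by our basis. Choose a finite set of primes $\Sigma_0\ni2$ outside of which $D$ is a unit, $\pi^0$ is unramified and $\Pi$ is $K_p$-spherical. Let $p\notin\Sigma_0$ split in $F$. The parameter of $\Pi_p$ is that of $\pi_p^0$ plus the trivial character. So on $\SO(V)$ the representation $\Pi_p$ is a sum of constituents of a unitary unramified principal series $I_p$. The constituents of $I_p$ are conjugate under the diagonal torus of $\mathrm{GSO}(V)$, since unitary unramified principal series of that group are irreducible \cite{Key}.

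\begin{lemma}\label{lem:GP}
Let $v$ be $\infty$ or a split prime outside $\Sigma_0$.
\begin{enumerate}
\item Let $q(x)\neq0$, and let $\tau$ be an irreducible tempered representation of $G_x^0(\Q_v)$. If $\Hom_{G_x^0N}(\Pi_v,\tau\otimes\psi_x)\neq0$, then $\tau$ is generic. At infinity, homomorphisms are continuous.
\item If $v=p$, then some $\mathcal{B}_{p,x}$ with $q(x)\ne0$ contains a generic supercuspidal representation.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $V\otimes\Q_v$ is split. We use the local Gross--Prasad theorem, proved in \cite{Wal} over $\Q_p$ and in \cite{CL,Che} over $\R$. Given tempered parameters $\mathcal{L}_8$ and $\mathcal{L}_4$ of $\SO_8$ and $\SO_5$, exactly one relevant pair in the product of their Vogan packets has a non-zero Bessel functional. Its characters $\eta_8,\eta_4$ are given by root numbers:
\[
\eta_8(\mathcal{L}')=\ep(\mathcal{L}'\otimes\mathcal{L}_4),\qquad\eta_4(\mathcal{L}'')=\ep(\mathcal{L}_8\otimes\mathcal{L}'').
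\]
Here $\mathcal{L}'\subset\mathcal{L}_8$ is an orthogonal summand of even dimension and $\mathcal{L}''\subset\mathcal{L}_4$ is a symplectic summand. The determinant factors of the general formula are trivial in this case.

At $p$ we have $\mathcal{L}_8=\mathcal{L}\oplus\mathcal{L}^\vee$, so $\eta_4=1$. Thus $\tau$ pairs with some constituent of $I_p$ if and only if it is generic. This gives (1). Take $\tau$ generic and supercuspidal, hence projective, and conjugate by the torus of $\mathrm{GSO}(V)$. This gives (2).

At infinity $\mathcal{L}_8=\delta_{a_1}\oplus\delta_{a_2}\oplus\delta_{a_3}\oplus\delta_0$. For $a\in\Z_{\ge0}$ and $c\in\frac12+\Z_{\ge0}$, the sign $\ep(\delta_a\otimes\delta_c)$ is $-1$ exactly when $a>c$. Suppose that $\tau$ is not generic. Then $\mathcal{L}_4=\delta_{c_1}\oplus\delta_{c_2}$ and $\eta_4(\delta_{c_j})=-1$ for both $j$. So an odd number of the $a_i$ exceed $c_j$, and no $c_j$ lies between $a_3$ and $a_2$. It follows that $\eta_8(\delta_{a_2}\oplus\delta_{a_3})=1$.

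On the other hand, a simple root $\alpha$ for a discrete series is compact exactly when its character is $-1$ on the element $\alpha(-1)$ of the dual torus \cite[\S6]{GP}. For the Harish-Chandra parameter $(a_2,a_3;a_1,0)$ of $\Pi_\infty$, the simple root joining $a_2$ and $a_3$ is compact. Hence $\eta_8(\delta_{a_2}\oplus\delta_{a_3})=-1$, a contradiction.
\end{proof}

\subsection{Fourier--Jacobi coefficients}

Let $\mathcal{U}$ be the unipotent radical of the stabilizer of $\langle b_2,b_3\rangle$. It is a Heisenberg group with centre $\{E(b_3,sb_2)\}$. It is normalized by $\SL_2=\SL(\langle b_2,b_3\rangle)$, in which we put $n_2(t)=E(b_3,tb_2^*)$. Let $\Omega$ be the Weil representation of $\SL_2\ltimes\mathcal{U}$ with central character $\psi$. We realize it on $\mathcal{S}(V_4)$, so that $E(b_2,v)$ acts by translation and evaluation at $0$ is invariant under $E(b_3,V_4)$ and $n_2(t)$.

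For $\varphi\in\Pi$ and $\phi\in\mathcal{S}(V_4(\A))$ with theta series $\vartheta_\phi$, put
\[
f(h)=\int_{[\mathcal{U}]}\varphi(uh)\overline{\vartheta_\phi(uh)}\,du .
\]
This function is rapidly decreasing on $[\SL_2]$. Let $x_m=b_2^*+mb_2$, so that $q(x_m)=m$. Unfolding $\vartheta_\phi$ shows that the coefficient of $f$ for the character $n_2(t)\mapsto\psi(mt)$ is
\begin{equation}\label{eq:FJ}
W_m(f)(h)=\int_{V_4(\A)}\varphi_{x_m}\big(E(b_2,v)h\big)\,\overline{(\Omega(h)\phi)(v)}\,dv .
\end{equation}

At a prime $p$, the function $f$ depends only on the image of $\varphi_p\otimes\bar\phi_p$ in the $\SL_2(\Q_p)$-module $\mathcal{J}_p=(\Pi_p\otimes\overline{\Omega}_p)_{\mathcal{U}}$. By Stone--von Neumann, the map
\[
j_m:\mathcal{J}_p\to\mathcal{B}_{p,x_m},\qquad\varphi_p\otimes\bar\phi_p\mapsto\int\bar\phi_p(v)E(b_2,v)\varphi_p\,dv,
\]
identifies its target with the $\psi(mt)$-coinvariants of $\mathcal{J}_p$. Let $\mathcal{J}_p^c$ be the supercuspidal summand of $\mathcal{J}_p$.

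\begin{lemma}\label{lem:Jc}
If $p\notin\Sigma_0$ splits in $F$, then $j_m(\mathcal{J}^c_p)\neq0$ for some $m\in\Q_p^\times$.
\end{lemma}

\begin{proof}
Every supercuspidal representation of $\SL_2(\Q_p)$ is generic for some character, so it suffices to prove $\mathcal{J}_p^c\ne0$. This property is invariant under the torus of $\mathrm{GSO}(V)$. Indeed, modulo the torus of $\SO(V)$, its elements fix the centre of $\mathcal{U}$, and then preserve $\Omega_p$. We may therefore replace $\Pi_p$ by $I_p$.

The open Bruhat cell gives a submodule $C_c^\infty(\mathcal{U})\otimes I'\subset I_p$, where $I'$ is a principal series of the Levi subgroup. It contributes $I'\otimes\overline\Omega_p$ to the coinvariants. As $V_4$ is split at $p$, the restriction of $\Omega_p$ to $\SL_2$ is the space of Schwartz functions on $2\times2$ matrices. This contains $C_c^\infty(\SL_2(\Q_p))$. Hence so does $I'\otimes\overline\Omega_p$.
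\end{proof}

\subsection{Choice of the local vectors}

Fix two distinct split primes $p_0,p_1\notin\Sigma_0$, and let $\Sigma=\Sigma_0\cup\{p_0,p_1\}$. For $p\in\Sigma$ and $x\in V_6(\Q_p)$ we define $\mathcal{G}_{p,x}\subset\mathcal{B}_{p,x}$. It is zero unless $q(x)$ is a non-zero local norm, and in that case it is given as follows.
\begin{itemize}
\item For $p\in\Sigma_0$, it is generated under $G_x$ by the vectors $\int_{N'}\beta(n)\,n\varphi\,dn$, where the Fourier transform of $\beta\in C_c^\infty(N')$ is supported on the split characters.
\item For $p=p_0$, it is the sum of the generic supercuspidal $G_x^0$-submodules.
\item For $p=p_1$, it is spanned by the spaces $g\cdot j_m(\mathcal{J}_p^c)$, over all $m\in\Q_p^\times$ and all $g\in M(\Q_p)$ carrying $\psi_{x_m}$ to $\psi_x$.
\end{itemize}
The stabilizer of $\psi_x$ in $M$ is $\{\pm1_V\}\times G_x$, and the torus of $\SL_2$ multiplies $m$ by arbitrary squares. So $\mathcal{G}_{p_1,x_m}$ is generated by $j_m(\mathcal{J}_{p_1}^c)$ under $G_{x_m}$.

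Let $\Pi_p^\circ$ be the space of vectors whose image in every $\mathcal{B}_{p,x}$ lies in $\mathcal{G}_{p,x}$. It is stable under $M(\Q_p)$. It is also non-zero. Indeed, some $\mathcal{G}_{p,x}$ is non-zero, by Lemmas \ref{lem:exchange}(1), \ref{lem:GP}(2) and \ref{lem:Jc}. The $M(\Q_p)$-orbit of $\psi_x$ is open, so $\Pi_p^\circ$ contains the $MN$-module compactly induced from $\mathcal{G}_{p,x}$ \cite{BZ}.

Let $\Pi^\circ$ be the set of pure tensors $\varphi\in\Pi$ with $\varphi_p\in\Pi_p^\circ$ for $p\in\Sigma$ and $\varphi_p$ spherical for $p\notin\Sigma$. There is no condition at infinity.

We shall use the following consequence of strong approximation. If $V'\supset V_2$ is a quadratic space of dimension at least three and $K'\subset\OO(V')(\A_f)$ is an open subgroup, then
\begin{equation}\label{eq:SA}
\OO(V')(\A_f)=\OO(V')(\Q)\cdot\OO(V_2)(\widehat{\Z})\cdot K' .
\end{equation}
To see this, remove the determinant and the spinor norm using $\OO(V_2)(\Q)$ and $\OO(V_2)(\widehat\Z)$, and then use the density of $\Spin(V')(\Q)$ in $\Spin(V')(\A_f)$. Note that $\OO(V_2)(\widehat\Z)$ preserves $\Pi^\circ$.

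\subsection{A coefficient with split stabilizer}

\begin{lemma}\label{lem:primitive}
There exist $\varphi\in\Pi^\circ$ and a non-zero $m\in\Z[1/\Sigma]$ with $\varphi_{x_m}(1)\neq0$.
\end{lemma}

\begin{proof}
Consider the triples $(\varphi,x,g)\in\Pi^\circ\times V_6(\Q)\times M(\A_f^\Sigma)$ with $\varphi_x(g)\ne0$. They exist, because \eqref{eq:SA} for $V$ gives an element of $\Pi^\circ$ which is non-zero at $1$. For any of them $q(x)\ne0$, by the condition at $p_0$. Define $x^g$ by $\psi_{x^g}(n)=\psi_x(gng^{-1})$. For $p\notin\Sigma$ the vector $x_p^g$ is integral, since $\varphi$ is $N(\Z_p)$-invariant. Choose a triple for which $\sum_{p\notin\Sigma}v_p(q(x_p^g))$ is minimal.

We claim that every $x_p^g$ with $p\notin\Sigma$ is primitive. Suppose that $p$ divides $x^g_p$. Let $t=(p,1)\in M(\Q_p)$ and $g'=gt^{-1}$, so that $x_p^{g'}=x_p^g/p$ is integral. The double coset $K_ptK_p$ is the union of $N(\Z_p)tK_p$ and of cosets $n_ih_iK_p$, where $n_i\in N(\Q_p)$ and the $\GL_1$-component of $h_i\in M(\Q_p)$ has valuation at most $0$. As $\varphi$ is a Hecke eigenvector, we get a relation
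\[
c\,\varphi_x(g')=p^6\varphi_x(g)+\sum_ic_i\,\varphi_x(g'h_i).
\]
So $\varphi_x$ is non-zero at $g'$ or at some $g'h_i$. This contradicts minimality.

Acting by $M(\Q)$, we can now arrange that $x=x_m$ and that $g\in\OO(V_6)(\A_f^\Sigma)$. Then $m\in\Z[1/\Sigma]$. For $p\notin\Sigma$, the vectors $x_m$ and $g_p^{-1}x_m$ are primitive and of the same length in a unimodular lattice. Witt's theorem over $\Z_p$ gives $g_p\in G_{x_m}(\Q_p)K_p$. So we may take $g\in G_{x_m}(\A_f)$, and \eqref{eq:SA} for $x_m^\perp$ reduces us to $g=1$.
\end{proof}

\begin{lemma}\label{lem:SL2}
Let $f$ be a smooth, square-integrable, cuspidal function on $[\SL_2]$ which is $\SL_2(\Z_p)$-invariant for $p\notin\Sigma$. Let $u\in\Z[1/\Sigma]^\times$. Suppose that $W_{un}(f)$ is non-zero on $\SL_2(\R)$ for some integer $n>0$ prime to $\Sigma$ with $\chi_F(n)=1$. Then the same holds for some prime $n\notin\Sigma$ which splits in $F$.
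\end{lemma}

\begin{proof}
View $f$ as a function on $\Gamma\backslash\SL_2(\R)$, for a principal congruence subgroup $\Gamma$ of level supported in $\Sigma$. It generates a Hilbert sum of irreducible representations, and a coefficient which vanishes identically for $f$ vanishes on all of them. So we may assume that $f$ has a fixed weight and Casimir eigenvalue.

Extend $f$ to $\GL_2(\A)$ and decompose it into finitely many factorizable cusp forms. By uniqueness of the archimedean Whittaker function, for $n>0$ prime to $\Sigma$ and $h\in\SL_2(\R)$ we have
\[
W_{un}(f)(h)=c(n)\,n^{-1/2}\,W_\infty(\diag(un,1)h).
\]
The factors at $\Sigma$ are periodic in $n$, and can be expanded in Dirichlet characters. So $c$ is a finite linear combination of the normalized Hecke eigenvalue systems $a_\eta$ of unitary cuspidal representations $\eta$ of $\GL_2(\A)$. The same holds for $c'=(1+\chi_F)c$, which is non-zero by hypothesis. Write $c'=\sum_j\alpha_ja_{\eta_j}$ with distinct $\eta_j$. Rankin--Selberg theory gives
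\[
\sum_{p\notin\Sigma}|c'(p)|^2p^{-s}=\Big(\sum_j|\alpha_j|^2\Big)\log\frac1{s-1}+O(1)\qquad(s\to1^+).
\]
Hence $c'(p)\ne0$ for some prime $p\notin\Sigma$. This prime splits, and $c(p)\ne0$.
\end{proof}

\begin{proposition}\label{prop:split}
There exist a split prime $p_2\notin\Sigma$, a number $m\in p_2\,\Z[1/\Sigma]^\times$ which is a norm from $F$, and a pure tensor $\varphi\in\Pi$ with the following properties. We have $\varphi_{x_m}(1)\ne0$, the vector $\varphi_p$ lies in $\Pi_p^\circ$ for $p\in\Sigma_0\cup\{p_0\}$, and $\varphi_p$ is spherical for $p\notin\Sigma$.
\end{proposition}

\begin{proof}
Start with $\varphi$ and $m$ from Lemma \ref{lem:primitive}. The image of $\varphi_{p_1}$ in $\mathcal{B}_{p_1,x_m}$ is a sum of $G_{x_m}$-translates of elements of $j_m(\mathcal{J}_{p_1}^c)$. After changing $\varphi_{p_1}$, we may assume that its image is $j_m(\gamma)$ with $\gamma\in\mathcal{J}^c_{p_1}$, and that $\varphi_{x_m}(h)\ne0$ for some $h\in G_{x_m}(\Q_{p_1})$. The group $\OO(V_2)$ commutes with $\SL_2$, so it preserves $j_m(\mathcal{J}^c_{p_1})$. By \eqref{eq:SA} we can again take $h=1$.

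Form the function $f$ from the following data. At $p_1$ take a lift of $\gamma$. At the other places take $\varphi_v\otimes\bar\phi_v$. Here $\phi_p$ is the characteristic function of the standard lattice for $p\notin\Sigma$, and at the remaining places $\phi_v\geq0$ is concentrated near $0$. Then $W_m(f)(1)\neq0$ by \eqref{eq:FJ}. The function $f$ is unramified outside $\Sigma$. It is cuspidal, because it generates a supercuspidal module at $p_1$.

Write $m=un$, with $u\in\Z[1/\Sigma]^\times$ and $n>0$ prime to $\Sigma$. The number $m$ is a local norm at $\Sigma_0$ by the definition of $\Pi_p^\circ$, and at $p_0,p_1,\infty$ because these places split. The product formula gives $\chi_F(n)=1$. By Lemma \ref{lem:SL2}, $W_{m'}(f)$ is non-zero on $\SL_2(\R)$ for some $m'=up_2$ with $p_2$ split.

By \eqref{eq:FJ} we then have $\varphi'_{x_{m'}}(1)\ne0$ for a pure tensor $\varphi'$ with the required local properties, since $E(b_2,v)$ lies in $M$. As before, $m'$ is a local norm at $\Sigma$ and at infinity. It is also one at the split prime $p_2$, and at all other primes, where it is a unit. By Hasse's norm theorem it is a norm from $F$.
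\end{proof}

\subsection{The Hasse principle}

\begin{theorem}\label{thm:hasse}
Let $F$ be real and, if it is a field, suppose that $\pi\not\simeq\pi\otimes\chi_F$. Then $\pi$ supports $(U_P,\psi_D)$ if and only if $F$ is admissible.
\end{theorem}

\begin{proof}
A non-zero global coefficient gives non-zero local functionals. Conversely, let $F$ be admissible, and take $\varphi$ and $x=x_m$ from Proposition \ref{prop:split}. The group $G_x^0$ is split. The restriction of $\varphi_x$ to $[G^0_x]$ is bounded and non-zero, and it is cuspidal by the condition at $p_0$. Let $\tau$ be an irreducible summand of the closed span of its translates in $L^2([G_x^0])$. Projection to $\tau$ gives, at each place $v$, an element of $\Hom_{G_x^0N}(\Pi_v,\tau_v\otimes\psi_x)$ which is non-zero on $\varphi_v$.

In particular $\tau_{p_0}$ is generic, so Proposition \ref{prop:SO5} applies. We check that every other component is generic.
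\begin{itemize}
\item For $p\in\Sigma_0$, the image of $\mathcal{G}_{p,x}$ in $\tau_p$ is non-zero. So $\tau_p$ supports a split character.
\item For $v\in\{p_1,p_2,\infty\}$, a non-generic $\tau_v$ would be tempered, which Lemma \ref{lem:GP}(1) excludes.
\item At the remaining primes $m$ is a unit, so $K_p\cap G_x^0(\Q_p)$ is hyperspecial and $\tau_p$ is unramified.
\end{itemize}
Thus $\tau$ has a non-zero Whittaker coefficient. This coefficient is an integral over a compact set, so it is continuous from $L^2$ to $L^2_{\mathrm{loc}}$. Hence it cannot vanish on all translates of $\varphi_x$. Lemma \ref{lem:exchange}(2) and Proposition \ref{prop:theta}(2) finish the proof.
\end{proof}

\section{Non-vanishing of the cycle classes}\label{s:cycles}

\subsection{The criterion}

We recall three facts, all used in \cite[\S5.3 and the proof of Proposition 8.1]{CLR}.
\begin{itemize}
\item[(a)] The integral $\mathcal{I}(\Phi,\Psi,s)=\mathcal{I}_S(\Phi,\Psi,s)L^S(s,\pi,\Spin)$ unfolds to the $(U_P,\psi_D)$-coefficient of $\Psi$. It has at most a simple pole at $s=1$, with residue $\frac12\widehat\Phi(0)\mathcal{P}_\H(\Psi)$.
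\item[(b)] If $\pi$ supports $(U_P,\psi_D)$ and $L^S(s,\pi,\Spin)$ has a pole at $s=1$, then $\mathcal{P}_\H\ne0$ on $\pi$ (\cite{PS}, \cite[Proposition 12.1]{GG}).
\item[(c)] Almost all Satake parameters of $\pi$ lie in $G_2(\C)$ if $\mathcal{P}_\H\ne0$ \cite[Propositions 5.1, 5.2]{GG}, and also if $L^S(s,\pi,\Spin)$ has a pole at $s=1$ \cite[Theorem 1.1]{GaS}.
\end{itemize}

\begin{theorem}\label{thm:main}
The three conditions of Theorem \ref{intro1} are equivalent. If they hold, then \eqref{hyp} is true for $\mu$ and $\Psi_f$ as in condition (1), for every factorizable $\Phi$ with $\widehat\Phi(0)\ne0$, and for $S$ large enough.
\end{theorem}

\begin{proof}
By \cite[Proposition 4.8]{CLR}, the pairing in (1) is a non-zero multiple of $\mathcal{P}_\H(\Psi^{[\lambda,\mu]})$. So (1) and (2) are equivalent by Corollary \ref{cor:arch}.

Under either (2) or (3), fact (c) gives, for $S$ large and $\chi\in\{1,\chi_F\}$,
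\[
L^S(s,\pi\otimes\chi,\Spin)=L^S(s,\chi)\,L^S(s,\pi,\Std\otimes\chi).
\]
By Lemma \ref{lem:L}, this has a simple pole at $s=1$ if $\chi=1$, and no pole otherwise.

Assume (2). We have just seen that there is a pole. By (a), $\pi$ supports $(U_P,\psi_D)$, so $F$ is admissible. Conversely, assume (3). Comparing poles shows that $\pi\not\simeq\pi\otimes\chi_F$ when $F$ is a field. Theorem \ref{thm:hasse} and (b) then give (2). The last assertion follows from (a), since the pole is simple.
\end{proof}

\subsection{Existence of admissible algebras}

\begin{theorem}\label{thm:exist}
Condition \eqref{adm} holds for every $D$ when $\pi_p$ is generic. If $L^S(s,\pi,\Spin)$ has a pole at $s=1$, there is $D_0\in\Q^\times$ with the following property: $F$ is admissible whenever $D>0$ and $D/D_0$ is a square at each of the finitely many primes where $\pi$ is not generic.
\end{theorem}

\begin{proof}
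The first assertion is Lemma \ref{lem:gen}. For the second, it suffices to show that $\pi$ supports $(U_P,\psi_{D_0})$ for some $D_0$, of either sign.

By the proof of \cite[Theorem 1.1]{GaS}, $\pi$ has a non-zero cuspidal exceptional theta lift to a form of $G_2$. This form is split, since among discrete series only those of Hodge type $(6,0)$ correspond to the compact one \cite[Theorem 3.5]{GrS}. By \cite[Theorem 3.1]{Gan}, the lift has a non-zero coefficient attached to an \'etale cubic algebra $E'$. The corresponding coefficient of the theta kernel is a sum over the embeddings of $E'$ into the self-adjoint endomorphisms of $\Q^6$. Each term is invariant under the adelic points of its stabilizer $R\simeq\mathrm{Res}_{E'/\Q}\SL_2$ in $\Sp_6$. Hence $\pi$ has a non-zero period over $R$ (see \cite[\S5]{GG}).

We claim that $\pi$ supports the trivial character of $x_{2\ep_1}$. If $E'$ has a factor $\Q$, this holds because cuspidal functions on $[\SL_2]$ have integral zero. Suppose that $E'$ is a field, and arrange that $R\cap U_3$ is a maximal unipotent subgroup of $R$. For the same reason, $\pi$ supports a character of $U_3$ which is trivial on $R\cap U_3$. It is given by a quadratic form on $\langle e_1,e_2,e_3\rangle$ which vanishes on the three eigenlines of $E'$. This form is isotropic over a cubic field, hence over $\Q$ by Springer's theorem. After conjugation by $\GL_3(\Q)$ it vanishes on $e_1$, which proves the claim.

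Expand to $U_K$. By cuspidality the resulting character is non-trivial. Conjugating by $\Sp_4(\Q)$, we may assume that it is non-trivial only on $x_{\ep_1-\ep_2}$. Expanding to $U_P$, we find that $\pi$ supports some $\psi_{T,z}$. Cuspidality excludes $T=0$. If $T$ had rank one, $\pi$ would support the character $\psi(au_{33})$ of $U_3$ for some $a\ne0$. The corresponding coefficient is cuspidal on the mirabolic subgroup of $\GL_3$. The expansion of Piatetski-Shapiro and Shalika would then make $\pi$ globally generic, whereas $\pi_\infty$ is not generic. So $T$ has rank two, and Lemma \ref{lem:z} applies.
\end{proof}

\subsection{The conjecture of Gross and Savin}

\begin{corollary}\label{cor:GS}
Let $\sigma$ and $\pi$ be as in Corollary \ref{intro3}, with no assumption on the Hodge type of $\pi_\infty$. Admissible algebras exist. A real $F$ is admissible if and only if, for some $\mu$ and some level, the \'etale realization of $\mathcal{Z}_{\H_F}^{[\lambda,\mu]}$ generates the trivial summand of $M_\ell(\pi_f)$.
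\end{corollary}

\begin{proof}
By \cite[Lemma 2.7, Corollary 2.8]{KS}, $\pi$ is tempered and $\pi_\infty$ is a discrete series. By the proof of \cite[Lemma 2.8]{CLR}, there is a cuspidal representation $\pi^{3,3}$ satisfying \textbf{(DS)} whose finite part is $\pi_f$. Its Spin $L$-function has a pole at $s=1$ \cite[Proposition 8.1]{CLR}. So Theorem \ref{thm:exist} provides admissible algebras. For each of them, Theorem \ref{thm:main} establishes the hypothesis of \cite[Theorem 8.6]{CLR}, whose conclusion is the desired one.

Conversely, suppose that the class has a non-zero $\pi_f^\vee$-component. Being of Hodge type $(3,3)$, it pairs non-trivially with a harmonic form coming from $\pi^{3,3}$. Then $\mathcal{P}_\H\ne0$ on $\pi^{3,3}$, and $F$ is admissible by Theorem \ref{thm:main}.
\end{proof}

\begin{remark}
In the same way, for admissible $F$ the hypothesis \eqref{hyp} can be removed from the statements on the conjectures of Tate and Beilinson in \cite[Corollaries 5.14, 5.15]{CLR}, when $\pi$ is tempered.
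\end{remark}

\end{document}
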